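\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage[letterpaper, portrait, margin=0.9in]{geometry}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\hb}{\mathfrak{h}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Hor}{Hor}

\title[Dimension jump at $p_u$ in hyperbolic space]{Dimension jump at the uniqueness threshold for percolation in hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

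\begin{abstract}
Consider Bernoulli percolation on a Cayley graph of a cocompact lattice $\Gamma$ in hyperbolic $3$-space. Above the uniqueness threshold $p_u$, the infinite cluster accumulates on the whole sphere at infinity. We prove that for $p\leq p_u$ the limit set of every cluster has dimension at most $2-\varepsilon$, where $\varepsilon>0$ depends on $\Gamma$ but not on the generating set. The dimension therefore jumps at $p_u$, in contrast to Lalley's continuity theorem in the hyperbolic plane. In every dimension $d\geq 3$ we prove the corresponding gap for the growth rate and the conical limit set of a cluster. In dimension three we reach the entire limit set through an analogue of the Ahlfors finiteness theorem, which shows that the clusters are geometrically finite up to and including $p_u$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a discrete, cocompact group of isometries of the hyperbolic space $\HH^d$. A \textbf{$\Gamma$-periodic graph} is a connected, locally finite, $\Gamma$-invariant graph $G=(V,E)$ whose vertex set is a non-empty locally finite subset of $\HH^d$. Every Cayley graph of $\Gamma$ has this form, as does the $1$-skeleton of every $\Gamma$-invariant tessellation by compact polyhedra. In \textbf{Bernoulli bond percolation}, whose law and expectation are written $\PP_p$ and $\EE_p$, the edges of $G$ are declared open independently with probability $p$. The components of the open subgraph are its \textbf{clusters}. We write $K_x$ for the cluster of $x$, fix a vertex $o$, and set
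\begin{align*}
p_c&=\inf\{p: \text{some cluster is infinite $\PP_p$-a.s.}\},\\
p_u&=\inf\{p: \text{exactly one cluster is infinite $\PP_p$-a.s.}\}.
\end{align*}
The infinite cluster is unique for all $p$ above the \textbf{uniqueness threshold} $p_u$ \cite{Sch}. The inequality $p_c<p_u$, conjectured by Benjamini and Schramm \cite{BS96}, was proved for these graphs by Hutchcroft \cite{H19}; a proof for all nonamenable quasi-transitive graphs is given in the recent preprint \cite{OAI}.

Our subject is the nature of the transition at $p_u$, for which there are two competing pictures. On planar tessellations the transition is gradual. The infinite cluster is already unique at $p_u$ \cite{BS01}, and Lalley \cite{Lal} proved for a family of such tessellations that the dimension of the limit set of a cluster rises continuously to that of the circle at infinity. For branching random walk on a hyperbolic group the transition is abrupt: the limit set passes from at most half the dimension of the boundary to the whole boundary \cite{HL,SWX}. Hutchcroft and Pan \cite{HP} found the first percolation models with a jump of this kind, namely products of a tree with an amenable group and lamplighter graphs over a tree. Their proof uses the radial symmetry of the tree and the infinite amenable fibres above it. A hyperbolic lattice has neither.

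The question is thus which picture describes $\HH^d$ for $d\geq3$. Hutchcroft \cite[Section 6.2]{H19} speculated that the branching random walk picture applies when $d$ is large, and Sakamoto \cite{Sak} recently raised the possibility that the dimension is discontinuous outside the planar case. Czajkowski \cite{Cz} put forward, for cocompact reflection groups, the weaker statement that limit sets have measure zero when $p<p_u$.

\medskip

\textbf{The dimension jump.} Let $\Sph=\partial\HH^d$ be the sphere at infinity with a round metric. The \textbf{limit set} $\Lambda(K)$ of a cluster $K$ is the set of its accumulation points in $\Sph$. Our main result settles the question in three dimensions, with no assumption on the lattice or on its generators.

\begin{theorem}[Dimension jump]\label{thm:jump}
For every discrete cocompact group $\Gamma$ of isometries of $\HH^3$ there exists $\varepsilon=\varepsilon(\Gamma)>0$ such that the following hold on every $\Gamma$-periodic graph.
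\begin{enumerate}
\item If $p\leq p_u$, then almost surely the limit set of every cluster has upper Minkowski dimension, and hence Hausdorff dimension, at most $2-\varepsilon$.
\item If $p>p_u$, then almost surely the limit set of the infinite cluster is all of $\Sph$.
\end{enumerate}
\end{theorem}

Since $\varepsilon$ does not depend on the graph, the interval $(2-\varepsilon,2)$ is forbidden for all generating sets and all values of $p$ at once. This resembles Corlette's gap theorem \cite{Cor} for discrete groups acting on quaternionic hyperbolic space. Corlette's gap comes from property (T), which real hyperbolic lattices do not have. Ours comes from the independence of the edges.

\medskip

\textbf{The growth gap.} The first half of the proof works in every dimension $d\geq 3$. Let $B(x,r)$ be the hyperbolic ball, which contains of order $e^{(d-1)r}$ vertices when $r$ is large. The \textbf{conical limit set} of $K$ consists of those $\xi\in\Sph$ for which some bounded neighbourhood of the ray from $o$ to $\xi$ contains infinitely many vertices of $K$.

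\begin{theorem}[Growth gap]\label{thm:growth}
Let $d\geq3$. For every discrete cocompact group $\Gamma$ of isometries of $\HH^d$ there exists $\varepsilon=\varepsilon(\Gamma)>0$ such that every $\Gamma$-periodic graph $G$ satisfies
\begin{equation}\label{eq:growth}
\EE_p|K_o\cap B(o,r)|\leq C_G\,e^{(d-1-\varepsilon)r}\qquad\text{for all $p\leq p_u$ and $r\geq 0$}
\end{equation}
for some $C_G<\infty$. Almost surely, the conical limit set of each infinite cluster has Hausdorff dimension at most $d-1-\varepsilon$ if $p\leq p_u$, and has full measure if $p>p_u$.
\end{theorem}

In particular $p_u<1$ and the infinite cluster is not unique at $p_u$, so the theorem fails for $d=2$. We deduce it from a spectral gap for random walk acting on the set of clusters. The size of this gap is measured by a version of the co-spectral radius of Ab\'ert, Fr\c{a}czyk and Hayes \cite{AFH,Hay}, and we bound it uniformly in $p$ and $G$. The main inputs are Tim\'ar's cluster repulsion theorem \cite{Tim} and a principle of Fr\c{a}czyk \cite{Fr} (see also \cite{CHV}), by which sparse factors of i.i.d.\ can be cut cheaply into finite pieces. We give a short proof of the form of this principle that we need.

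\subsection{Geometric finiteness}
Theorem \ref{thm:growth} does not by itself restrict the entire limit set. For example, an infinite normal subgroup of $\Gamma$ with nonamenable quotient has growth rate less than $d-1$, yet its orbits accumulate everywhere. One has to control the probability that a cluster enters a distant half-space, and this is not determined by the probability that it comes near a distant point.

For Kleinian groups this difficulty is resolved by geometric finiteness, which says that a neighbourhood of the convex core has finite volume. Our last theorem is the corresponding statement for percolation. Let $\widehat K$ be the closed $1$-neighbourhood of the closed convex hull of the vertices of $K$.

\begin{theorem}[Geometric finiteness]\label{thm:hull}
Let $G$ be a $\Gamma$-periodic graph in $\HH^3$. There exist $\varepsilon=\varepsilon(\Gamma)>0$ and $C_G<\infty$ such that, for all $p\leq p_u$, the expected number of clusters whose convex hull meets a given unit ball is at most $C_G$, and
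\[
\EE_p\vol\bigl(\widehat K_o\cap B(o,r)\bigr)\leq C_G\,e^{(2-\varepsilon)r}\qquad\text{for all $r\geq0$.}
\]
\end{theorem}

The proof is modelled on the finiteness theorems of Ahlfors \cite{Ahl} and Sullivan \cite{Sul}, in which the number of generators of a Kleinian group bounds the dimension of a space of differentials on the sphere. Here the degree of $G$ replaces the number of generators, and dimension is counted per vertex by mass transport, as for $\ell^2$-Betti numbers \cite{Gab}. The use of such finiteness theorems to bound Minkowski dimension goes back to Bishop and Jones \cite{BJ}.

\begin{remark}
One cannot in general take $\varepsilon=1$ in Theorem \ref{thm:jump}, which would be the literal analogue of the bound $1/2$ in \cite{HP}. We only sketch the reason, since it is not used below. Let $\Gamma$ be the fundamental group of the double of a compact hyperbolic $3$-manifold $N$ with totally geodesic boundary. The subgroup $\Gamma_0=\pi_1(N)$ is one-ended, convex cocompact and malnormal, and its limit set has dimension greater than $1$. By relative hyperbolicity \cite{Os}, collapsing the cosets of $\Gamma_0$ in a Cayley graph of $\Gamma$ leaves at most $C^n$ simple paths of length $n$ between two adjacent cosets. For small $p$ these cosets are therefore unlikely to be connected, however many generators we add from $\Gamma_0$. Adding enough of them produces non-unique infinite clusters, one of which accumulates on the whole limit set of $\Gamma_0$.
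\end{remark}

\begin{remark}
We make no claim about continuity of the dimension below $p_u$, or about non-conical limit points when $d\geq4$. The assumption $d\geq3$ enters through Lemma \ref{lem:filling}. The assumption $d=3$ enters through the conformal invariance of the $L^2$ norm of $1$-forms on a surface.
\end{remark}

\section{Proof}

\subsection{Mass transport and cluster repulsion}
Fix $d\geq3$, the group $\Gamma$ and the graph $G$. By Selberg's lemma we may pass to a finite-index subgroup, chosen independently of $G$, and assume that $\Gamma$ is torsion-free and preserves orientation. It then acts freely on $\HH^d$ and on $E$. Fix a bounded Borel fundamental domain $F$, a smooth compactly supported function $\psi\geq0$ whose translates $\psi_\gamma=\psi\circ\gamma^{-1}$ sum to $1$, and an open ball $U$ containing $\overline F$ and the support of $\psi$. The finite set $S=\{\gamma:\gamma U\cap U\neq\emptyset\}$ generates $\Gamma$. The symbol $\lesssim$ hides a constant depending only on $\Gamma$ and these choices, while $\lesssim_G$ also allows dependence on $G$ and $o$. No constant depends on $p$.

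A \textbf{factor} is a measurable, $\Gamma$-equivariant function of an i.i.d.\ family $(X^g)_{g\in\Gamma}$ with values in a standard atomless probability space. Percolation is a factor, and we may adjoin countably many further i.i.d.\ families whenever we need extra randomness. In particular, we give the vertices i.i.d.\ uniform \textbf{marks} independent of the percolation. We drop the subscript from $\PP_p$ and $\EE_p$, and write $\cK$ for the set of all clusters.

The \textbf{mass-transport principle} says that $m(F\times\HH^d)=m(\HH^d\times F)$ for every measure $m$ on $\HH^d\times\HH^d$ invariant under the diagonal action. It follows by summing $m(F\times\gamma F)=m(\gamma^{-1}F\times F)$ over $\gamma$. We apply it to group elements by identifying $\Gamma$ with the orbit of a point of $F$. For a factor $f:\HH^d\to[0,\infty]$ we put $\langle f\rangle=\EE\int_Ff$. If $(f_g)_{g\in\Gamma}$ is a factor family of non-negative functions, the principle gives
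\begin{equation}\label{eq:mtp}
\Bigl\langle\sum_gf_g\Bigr\rangle=\EE\|f_1\|_{L^1(\HH^d)}.
\end{equation}

We call $p\in(0,1)$ a \textbf{non-uniqueness parameter} if the probability of having exactly one infinite cluster is zero. By ergodicity this probability is $0$ or $1$, so every $p\in(0,p_u)$ is such a parameter.

Tim\'ar's theorem \cite[Theorem 1.1]{Tim} states that in Bernoulli percolation on a unimodular quasi-transitive graph, such as $G$, any two distinct infinite clusters are almost surely adjacent at only finitely many vertices. We use it in the following form.

\begin{lemma}\label{lem:centre}
Let $p\in(0,1)$. There is a factor that assigns an element $c(K,K')\in\Gamma$ to each ordered pair of distinct clusters. If $p$ is a non-uniqueness parameter, then no factor selects a single cluster with positive probability.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:centre}]
We claim that for each $r\geq1$ only finitely many vertices of $K'$ have graph distance $r$ from $K$. This is trivial if either cluster is finite, and for $r=1$ it is Tim\'ar's theorem. Let $r\geq2$ and condition on $K=K_x$. For each vertex $v$ at distance $r$ from $K$, choose an edge $e_v$ joining it to a vertex at distance $r-1$. These edges do not touch $K$. Explore the cluster of a vertex $y\notin K$ breadth-first, one edge at a time. If it contains infinitely many such $v$, then infinitely many of the edges $e_v$ are examined, and almost surely infinitely many of them are open. The claim follows by induction on $r$.

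The vertices of $K'$ closest to $K$ thus form a finite set. Let $c(K,K')$ be the element $\gamma$ for which $\gamma F$ contains the one with the largest mark.

Suppose that a factor selects a cluster $K$ with positive probability. It cannot be finite, as otherwise all vertices of $G$ could send unit mass to it. If $K'$ were another infinite cluster, all vertices of $K'$ could send unit mass to $c(K,K')$. Both cases violate the mass-transport principle, so $K$ is the unique infinite cluster.
\end{proof}

\subsection{Sparse factors}
The next lemma is a version of Fr\c{a}czyk's principle \cite{Fr}. As in his work, each point of a sparse set is sent to a location that carries information about its membership of the set. We measure this information using the F\"ollmer drift \cite{Fol}.

\begin{lemma}\label{lem:sparse}
Let $W\subseteq\Gamma$ be a factor with $\theta=\PP(1\in W)\in(0,1/2]$. There is a factor $\varphi:W\to\Gamma$ with finite fibres such that
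\[
\PP\bigl(1,\gamma\in W\text{ and }\varphi(1)\neq\varphi(\gamma)\bigr)\lesssim\frac{\theta}{\sqrt{\log(1/\theta)}}\qquad\text{for every $\gamma\in\Gamma$.}
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:sparse}]
After a measure isomorphism, we may assume that the variables $X^g$ determining $W$ are independent Brownian motions on $[0,1]$. Given an event $A$ of positive probability, let $M^A_t$ be its conditional probability given all these paths up to time $t$, and let $\QQ_A=\PP(\,\cdot\mid A)$. By martingale representation, $\dd M^A_t=m_t\cdot\dd X_t$ for a unique predictable $\ell^2(\Gamma)$-valued process $m$. Under $\QQ_A$ we have $\inf_tM^A_t>0$, so $v^A=m/M^A$ belongs to $L^2([0,1];\ell^2(\Gamma))$, whose norm we denote by $\|\cdot\|$. By Girsanov's theorem, $Y^A_t=X_t-\int_0^tv^A_s\,\dd s$ is a family of independent Brownian motions under $\QQ_A$.

If $A'\subseteq A$ has positive probability, It\^o's formula gives, $\QQ_{A'}$-almost surely,
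\begin{equation}\label{eq:ito}
\log\frac{M^{A'}_t}{M^A_t}=\log\frac{\PP(A')}{\PP(A)}+\int_0^t(v^{A'}-v^A)\cdot\dd Y^{A'}+\frac12\int_0^t|v^{A'}-v^A|^2\,\dd s .
\end{equation}
The left side is non-positive. Localizing and taking expectations yields
\begin{equation}\label{eq:drift}
\EE\bigl[\|v^{A'}-v^A\|^2\bigm|A'\bigr]\leq2\log\frac{\PP(A)}{\PP(A')}.
\end{equation}

Put $A_\gamma=\{\gamma\in W\}$, $v^\gamma=v^{A_\gamma}$ and $L=\log(1/\theta)$. Take $A'=A_\gamma$ and let $A$ be the sure event. Then \eqref{eq:ito} at $t=1$ reads $L=\int_0^1v^\gamma\cdot\dd Y^{A_\gamma}+\frac12\|v^\gamma\|^2$, and by \eqref{eq:drift} the stochastic integral has second moment at most $2L$. Hence $v^\gamma\neq0$ on $A_\gamma$, and Chebyshev's inequality gives
\begin{equation}\label{eq:big}
\PP\bigl(A_\gamma\cap\{\|v^\gamma\|^2<L\}\bigr)\leq8\theta/L.
\end{equation}
Next let $A'=A_1\cap A_\gamma$, and write $\PP(A')=s\theta$; we may assume that $s>0$. Applying \eqref{eq:drift} with $A=A_1$ and with $A=A_\gamma$ gives
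\begin{equation}\label{eq:close}
\EE\bigl[\|v^1-v^\gamma\|\mathbf 1_{A'}\bigr]\leq2s\theta\sqrt{2\log(1/s)}\lesssim\theta.
\end{equation}

For $\gamma\in W$ define a probability vector on $\Gamma$ by $\pi_\gamma(g)=\|v^\gamma\|^{-2}\int_0^1v^\gamma_t(g)^2\,\dd t$. These vectors form a factor, by uniqueness in the martingale representation, and Cauchy--Schwarz gives $\|\pi_1-\pi_\gamma\|_1\leq4\|v^1-v^\gamma\|/\|v^1\|$. We sample from them by the standard coupling: take fresh i.i.d.\ exponential variables $(\eta_g)_{g\in\Gamma}$ and let $\varphi(\gamma)$ be the $g$ minimizing $\eta_g/\pi_\gamma(g)$. Two vectors $\pi,\pi'$ that are positive at $g$ both choose $g$ with probability
\[
\Bigl(\sum_{g'}\max\Bigl\{\frac{\pi(g')}{\pi(g)},\frac{\pi'(g')}{\pi'(g)}\Bigr\}\Bigr)^{-1}\geq\frac{\min\{\pi(g),\pi'(g)\}}{\sum_{g'}\max\{\pi(g'),\pi'(g')\}},
\]
so they choose differently with probability at most $\|\pi-\pi'\|_1$. The required estimate now follows from \eqref{eq:big} and \eqref{eq:close}. The fibres are finite by mass transport, each $\gamma\in W$ sending unit mass to $\varphi(\gamma)$.
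\end{proof}

\subsection{An isoperimetric inequality}
A \textbf{discrete field} is a factor $v=(v_K)_{K\in\cK}$ consisting of one function $v_K:\Gamma\to[0,\infty)$ for each cluster. The group acts on the index $K$ as well as on the argument. We set
\[
\|v\|_1=\EE\sum_Kv_K(1),\qquad\|\nabla v\|_1=\sum_{s\in S}\EE\sum_K|v_K(1)-v_K(s)|.
\]
The aim of this subsection is the following estimate, in which the graph $G$ plays no role beyond supplying the index set $\cK$.

\begin{lemma}\label{lem:iso}
If $p$ is a non-uniqueness parameter, then $\|v\|_1\lesssim\|\nabla v\|_1$ for every discrete field with $\|v\|_1<\infty$.
\end{lemma}

We begin with the geometric fact that distinguishes $d\geq3$ from $d=2$.

\begin{lemma}\label{lem:filling}
There is a linear map taking each smooth compactly supported $1$-form $\alpha$ on $\HH^d$ to a smooth function $f$ with
\[
\|f\|_{L^1}\leq\frac{\|\alpha\|_{L^1}}{d-1}\qquad\text{and}\qquad\|\alpha-\dd f\|_{L^1}\leq\frac{\|\dd\alpha\|_{L^1}}{d-2}.
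\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:filling}]
In half-space coordinates $(z,h)\in\mathbb R^{d-1}\times(0,\infty)$, write $\alpha=\alpha_z\cdot\dd z+\alpha_h\,\dd h$ and let $f(z,h)=\int_0^h\alpha_h(z,s)\,\dd s$. Then $\alpha-\dd f$ has no vertical component, and its horizontal component is $\int_0^h(\partial_s\alpha_z-\nabla_z\alpha_h)\,\dd s$. In Euclidean norms we therefore have
\[
|f(z,h)|\leq\int_0^h|\alpha(z,s)|\,\dd s,\qquad|(\alpha-\dd f)(z,h)|\leq\int_0^h|\dd\alpha(z,s)|\,\dd s.
\]
The hyperbolic $L^1$ norm of a $k$-form is the integral of its Euclidean norm against $h^{k-d}\,\dd z\,\dd h$. Both claims follow from $\int_s^\infty h^{k-d}\,\dd h=s^{k+1-d}/(d-k-1)$ with $k=0,1$.
\end{proof}

A \textbf{labelling} is a factor $a:\Gamma\to\{0\}\cup\{\delta_K:K\in\cK\}\subseteq\ell^1(\cK)$. It attaches at most one cluster to each group element, and that cluster need not be nearby. Its \textbf{perimeter} is $\Per(a)=\sum_{s\in S}\PP(a(1)\neq a(s))$.

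\begin{lemma}\label{lem:label}
If $p$ is a non-uniqueness parameter, then $\PP(a(1)\neq0)\lesssim\Per(a)$ for every labelling $a$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:label}]
We will find $b_0=b_0(\Gamma)\in(0,1/2]$ such that, whenever $\Per(a)\leq b_0$, there is a labelling $a'$ with
\begin{equation}\label{eq:improve}
\Per(a')\leq\tfrac12\Per(a)\qquad\text{and}\qquad\PP(a'(1)\neq a(1))\lesssim\Per(a).
\end{equation}
This suffices. Indeed, the lemma is trivial if $\Per(a)>b_0$. Otherwise we iterate \eqref{eq:improve}, and by Borel--Cantelli the labellings converge to a labelling $a_\infty$ with $\Per(a_\infty)=0$ and $\PP(a_\infty(1)\neq a(1))\lesssim\Per(a)$. This limit is constant on $\Gamma$, so it vanishes by Lemma \ref{lem:centre}.

To construct $a'$, we cut the gradient of $a$ into finite pieces and almost cancel each piece using Lemma \ref{lem:filling}. Let $W=\{\gamma:a(\gamma s)\neq a(\gamma)\text{ for some }s\in S\}$, whose density $\theta$ is at most $\Per(a)$. If $\theta=0$ take $a'=a$. Otherwise let $\varphi$ be given by Lemma \ref{lem:sparse}, write $\theta'=\theta/\sqrt{\log(1/\theta)}$, and define
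\[
\tilde a=\sum_\gamma\psi_\gamma\,a(\gamma),\qquad\chi_g=\sum_{\gamma\in\varphi^{-1}(g)}\psi_\gamma,\qquad\alpha_{K,g}=\chi_g\,\dd\tilde a_K,
\]
where $\tilde a_K$ is the $K$-coordinate of $\tilde a$. Each $\alpha_{K,g}$ is smooth and compactly supported.

If $\gamma\notin W$ then $\tilde a$ equals $a(\gamma)$ throughout $\gamma U$. Thus, at a point $x$ where $\dd\tilde a\neq0$, every $\gamma$ with $x\in\gamma U$ lies in $W$. It follows that $\sum_g\alpha_{K,g}=\dd\tilde a_K$. The function $\sum_{K,g}|\alpha_{K,g}|$ is $\lesssim1$, and it vanishes on $F$ unless $1\in W$. Since $\dd\alpha_{K,g}=\dd\chi_g\wedge\dd\tilde a_K$, the function $\sum_{K,g}|\dd\alpha_{K,g}|$ is also $\lesssim1$, and it vanishes on $F$ unless $1,s\in W$ and $\varphi(1)\neq\varphi(s)$ for some $s\in S$. Consequently
\begin{equation}\label{eq:alpha}
\Bigl\langle\sum_{K,g}|\alpha_{K,g}|\Bigr\rangle\lesssim\theta,\qquad\Bigl\langle\sum_{K,g}|\dd\alpha_{K,g}|\Bigr\rangle\lesssim\theta'.
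\end{equation}

Apply Lemma \ref{lem:filling} to $\alpha_{K,g}$ to obtain a function $f_{K,g}$. We use the $g$-translate of a fixed coordinate system, so that these functions form a factor. Let $u_K=\tilde a_K-\sum_gf_{K,g}$. By \eqref{eq:mtp}, \eqref{eq:alpha} and Lemma \ref{lem:filling},
\[
\Bigl\langle\sum_{K,g}|f_{K,g}|\Bigr\rangle\lesssim\theta,\qquad\Bigl\langle\sum_{K,g}|\alpha_{K,g}-\dd f_{K,g}|\Bigr\rangle\lesssim\theta'.
\]
In particular both series converge locally in $L^1$, and $\dd u_K=\sum_g(\alpha_{K,g}-\dd f_{K,g})$ in the weak sense. Let $\bar u(\gamma)\in\ell^1(\cK)$ be the average of $u$ over $\gamma F$. The first bound, and the second combined with the $L^1$ Poincar\'e inequality on a ball containing $\bigcup_{s\in S}sF$, give
\begin{equation}\label{eq:ubar}
\EE\|\bar u(1)-a(1)\|_{\ell^1}\lesssim\theta,\qquad\sum_{s\in S}\EE\|\bar u(1)-\bar u(s)\|_{\ell^1}\lesssim\theta'.
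\end{equation}

It remains to round $\bar u$ to a labelling. For $t\in(0,1)$, let $a_t(\gamma)=\delta_K$ if $\|\bar u(\gamma)-\delta_K\|_{\ell^1}<t$, which holds for at most one $K$, and let $a_t(\gamma)=0$ if there is no such $K$. By the triangle inequality, the set of $t$ with $a_t(1)\neq a(1)$ has measure at most $\|\bar u(1)-a(1)\|_{\ell^1}$. Likewise, the set of $t$ with $a_t(1)\neq a_t(s)$ has measure at most $2\|\bar u(1)-\bar u(s)\|_{\ell^1}$. By \eqref{eq:ubar} and Markov's inequality, some deterministic $t$ satisfies both $\PP(a_t(1)\neq a(1))\lesssim\theta$ and $\Per(a_t)\lesssim\theta'$. Since $\theta'\leq\Per(a)/\sqrt{\log(1/b_0)}$, this proves \eqref{eq:improve} when $b_0$ is small enough.
\end{proof}

A general field may attach many clusters to the same element. Cluster repulsion controls this overlap.

\begin{proof}[Proof of Lemma \ref{lem:iso}]
By decomposing into level sets we may assume that each $v_K$ is $\{0,1\}$-valued. Let $N=\sum_Kv_K$, and for $g\in\Gamma$ let
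\[
\Phi_g=\sum_{K\neq K':\,c(K,K')=g}\frac{v_Kv_{K'}}{N},
\]
with $0/0=0$. Then $\sum_g\Phi_g=(N-1)_+$, so $\EE\sum_\gamma\Phi_1(\gamma)=\EE(N(1)-1)_+<\infty$ by mass transport. Since $\Gamma$ is nonamenable, every $\Phi\in\ell^1(\Gamma)$ satisfies $\sum_\gamma|\Phi(\gamma)|\lesssim\sum_{\gamma}\sum_{s\in S}|\Phi(\gamma)-\Phi(\gamma s)|$. Applying this to $\Phi_1$ and using mass transport again,
\[
\EE(N(1)-1)_+\lesssim\sum_{s\in S}\EE\sum_g|\Phi_g(1)-\Phi_g(s)|\leq3\|\nabla v\|_1.
\]
The last step holds because $w\mapsto w\otimes w/\|w\|_{\ell^1}$ is $3$-Lipschitz from $\ell^1(\cK)$ to $\ell^1(\cK^2)$. The labelling $a=v\mathbf 1(N=1)$ has perimeter at most $\|\nabla v\|_1$, and
\[
\|v\|_1=\EE N(1)\leq\PP(a(1)\neq0)+2\EE(N(1)-1)_+.
\]
Lemma \ref{lem:label} completes the proof.
\end{proof}

\subsection{The growth gap}
A \textbf{field} is a factor $u=(u_K)_{K\in\cK}$ of measurable functions $\HH^d\to\mathbb R$. We use the inner product $(u,w)=\EE\int_F\sum_Ku_Kw_K$ and its norm $\|\cdot\|_2$. For an integer $n\geq0$, let $A_nu_K(x)$ be the average of $u_K$ over the annulus $\{y:n\leq\dist(x,y)<n+1\}$.

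\begin{lemma}\label{lem:gap}
There exists $\varepsilon=\varepsilon(\Gamma)\in(0,1)$ such that, at every non-uniqueness parameter, every non-negative field $w$ with $\|w\|_2<\infty$ satisfies
\begin{align}
\|A_nw\|_2&\lesssim e^{-\varepsilon n}\|w\|_2&&\text{for all $n\geq0$,}\label{eq:annulus}\\
\EE\int_{B(o,r)}w_{K_o}&\lesssim_Ge^{(d-1-\varepsilon)r}\|w\|_2&&\text{for all $r\geq0$.}\label{eq:ball}
\end{align}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:gap}]
Let $\rho\geq1$ exceed the diameter of $\bigcup_{s\in S}sF$, and let $P$ average over balls of radius $\rho$. By mass transport, $P$ is a self-adjoint contraction on fields and
\[
\mathcal E(u):=\|u\|_2^2-(u,Pu)=\frac1{2\vol B(o,\rho)}\,\EE\int_F\int_{B(x,\rho)}\sum_K(u_K(x)-u_K(y))^2\,\dd y\,\dd x.
\]
Let $v_K(\gamma)$ be the average of $u_K^2$ over $\gamma F$. Lemma \ref{lem:iso} and Cauchy--Schwarz give
\[
\|u\|_2^2\lesssim\|\nabla v\|_1\lesssim\EE\int_F\int_{B(x,\rho)}\sum_K|u_K(x)^2-u_K(y)^2|\,\dd y\,\dd x\lesssim\|u\|_2\,\mathcal E(u)^{1/2}.
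\]
As $|(u,Pu)|\leq(|u|,P|u|)$, we conclude that $\|P\|\leq1-c$ for some $c=c(\Gamma)>0$.

Start the random walk with kernel $P$ at $x$. It first reaches distance at least $n$ from $x$ at a time $k\geq n/\rho$, and its distance is then at most $n+\rho$. The measure $\sum_{k\geq n/\rho}P^k(x,\cdot)$ therefore gives mass at least $1$ to the distances in $[n,n+\rho]$. It is invariant under rotations about $x$, so it gives mass $\gtrsim e^{-(d-1)n}$ to $B(y,2\rho)$ whenever $n\leq\dist(x,y)<n+1$. The density of $P^3$ is bounded below at distances up to $2\rho$. Hence $A_n\lesssim\sum_{k\geq n/\rho}P^{k+3}$ as kernels, which gives \eqref{eq:annulus}.

Finally, let $u_K(x)=\mathbf 1(\gamma o\in K)$ for $x\in\gamma F$. Then $\|u\|_2^2=\vol F$ and $(u,A_nw)=\EE\int_FA_nw_{K_o}$. For $x\in F$, the ball $B(o,r)$ is covered by the annuli about $x$ with $n\leq r+C_G$. Thus
\[
\EE\int_{B(o,r)}w_{K_o}\lesssim\sum_{n\leq r+C_G}e^{(d-1)n}(u,A_nw),
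\]
and \eqref{eq:ball} follows from \eqref{eq:annulus}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:growth}]
The field $w_K(y)=|K\cap B(y,1)|$ has $\|w\|_2\lesssim_G1$, so \eqref{eq:ball} gives \eqref{eq:growth} for $p<p_u$, with a constant independent of $p$. Each function $p\mapsto\PP_p(x\in K_o)$ is a supremum of increasing polynomials and is therefore left-continuous. Hence \eqref{eq:growth} holds at $p_u$ too. If the infinite cluster were unique at $p_u$, the Harris inequality would give $\inf_x\PP_{p_u}(x\in K_o)>0$, contrary to \eqref{eq:growth}. It follows that $p_u<1$ and that \emph{every $p\in(0,p_u]$ is a non-uniqueness parameter}.

Let $p\leq p_u$ and $s>d-1-\varepsilon$. Then $\sum_{x\in K_o}e^{-s\dist(o,x)}<\infty$ almost surely. The rays from $o$ that meet $B(x,R)$ end in a set of diameter at most $C_Re^{-\dist(o,x)}$, and every conical limit point lies in infinitely many of these sets for some integer $R$. The conical limit set therefore has zero $s$-dimensional Hausdorff measure. As $o$ is arbitrary, this holds for all clusters.

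Let $p>p_u$. By cocompactness, the probability that $B(x,R)$ meets the infinite cluster tends to $1$ as $R\to\infty$, uniformly in $x$. Applying Fatou's lemma along a ray shows that each fixed $\xi\in\Sph$ is almost surely a conical limit point. By Fubini's theorem the conical limit set has full measure.
\end{proof}

\subsection{Horoballs}
From now on $d=3$ and $0<p\leq p_u$. Let $\nu_x$ be the visual probability measure on $\Sph$ seen from $x$. In half-space coordinates $x=(z_x,h_x)\in\mathbb C\times(0,\infty)$, its density at $\zeta\in\mathbb C$ is $\pi^{-1}h_x^2(|\zeta-z_x|^2+h_x^2)^{-2}$. To \textbf{put $\xi$ at infinity} is to choose such coordinates with $\xi=\infty$. The horoballs based at $\xi$ are then the sets $\{h\geq t\}$, and
\begin{equation}\label{eq:poisson}
\frac{\dd\nu_y}{\dd\nu_x}(\xi)=\Bigl(\frac{h_y}{h_x}\Bigr)^2.
\end{equation}
Let $\Hor(K)$ be the set of $\xi$ such that some horoball based at $\xi$ contains infinitely many vertices of $K$.

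\begin{lemma}\label{lem:light}
Almost surely, $\Hor(K)$ has measure zero for every cluster $K$.
\end{lemma}

The proof combines Lemma \ref{lem:gap} with a Burton--Keane argument \cite{BK} inside a horoball, similar to the relative Burton--Keane theorem of \cite{HP2}.

\begin{proof}[Proof of Lemma \ref{lem:light}]
It suffices to show that almost every $\xi$ lies in $\Hor(K)$ for at most two clusters. In that case the field $u_K(x)=\nu_x(\Hor(K))$ has $\sum_Ku_K\leq2$, so $\|u\|_2<\infty$. Each $u_K$ is harmonic, so $A_nu=u$ for all $n$, and \eqref{eq:annulus} forces $u=0$.

Describe a horoball $\hb$ by its base point $\xi$ and its signed distance $t$ from $x$, with $t\leq0$ when $x\in\hb$. By \eqref{eq:poisson}, the measure $\lambda=e^{2t}\,\dd t\,\dd\nu_x(\xi)$ on horoballs does not depend on $x$, and so is invariant under isometries. The horoballs containing a given point have measure $1/2$. We use mass transport with respect to $\PP\times\lambda$.

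Given $\hb$ and an integer $r$, call a vertex $v\in\hb$ a \textbf{fork} if the following conditions hold:
\begin{enumerate}
\item $v$ has the largest mark within graph distance $2r$;
\item every edge of the graph ball of radius $r$ around $v$ is open;
\item after the vertices of this ball are deleted from $K_v$, at least three of the remaining components have infinitely many vertices in $\hb$.
\end{enumerate}
We call all the remaining components the \textbf{branches} of $v$. The balls of distinct forks are disjoint. Suppose that, with positive probability, a positive measure of points $\xi$ lie in $\Hor(K)$ for three clusters. Taking $\hb$ and $r$ large and opening the ball around $o$, we see that for some $r$ the event that $o$ is a fork has positive $\PP\times\lambda$ measure.

A vertex $y$ lies in a fork-free branch of at most one fork. Indeed, if it lies in a fork-free branch of $v$, then it is joined to $v$ without meeting the ball of any other fork $v'$, so the branch of $v'$ containing $y$ also contains $v$. Let each vertex of $\hb$ send unit mass to this fork, if there is one. Mass transport shows that, almost everywhere, each branch with infinitely many vertices in $\hb$ contains a fork.

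Now take coordinates with $\hb=\{h\geq1\}$, and place a square grid of mesh $n$ on $\mathbb C$ with uniformly random position and direction. Group together the vertices with $1\leq h\leq n$ that lie over the same square, and leave the other vertices of $\hb$ as singletons. This partitions $V\cap\hb$ into finite classes, and its law does not depend on the coordinates. Call a fork \textbf{interior} if three of its branches contain forks of its own class. By the previous paragraph, each fork is interior with probability tending to $1$ as $n\to\infty$.

On the other hand, at most half of the forks in a class are interior. To see this, contract the ball of every fork, and in each cluster take a minimal tree joining the forks of the class. Its leaves are forks of the class, interior forks have degree at least three, and a finite tree has at least as many leaves as vertices of degree at least three. In a class with $k$ forks, let each fork send mass $1/k$ to each interior fork. Mass transport gives
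\[
\sum_{v\in V\cap F}(\PP\times\lambda)(v\text{ is an interior fork})\leq\frac12\sum_{v\in V\cap F}(\PP\times\lambda)(v\text{ is a fork}),
\]
where the left side is also averaged over the grid. The sum on the right is finite and positive, so letting $n\to\infty$ gives a contradiction.
\end{proof}

For $x\in V$, let $D_x$ be the set of $\xi$ such that $x$ is the unique highest vertex of $K_x$ when $\xi$ is put at infinity. Two given vertices have equal height only for a null set of $\xi$. By Lemma \ref{lem:light}, the sets $(D_x)_{x\in K}$ therefore partition $\Sph$ up to a null set, for every cluster $K$. If each vertex $y$ sends mass $\nu_y(D_x)$ to each $x\in K_y$, then it sends total mass $1$, and hence
\begin{equation}\label{eq:summable}
\sum_{y\in K_x}\nu_y(D_x)<\infty\qquad\text{almost surely, for every $x\in V$.}
\end{equation}

\subsection{The Ahlfors argument}
We now know that a cluster seen from a typical point at infinity has bounded height, and we must show that it also has bounded width. For $\xi\in D_x$, put $\xi$ at infinity and let
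\[
H_x(\xi)=\max\Bigl\{h_x,\ \sup_{y\in K_x}|z_y-z_x|\Bigr\},\qquad R_x(\xi)=\frac{H_x(\xi)}{h_x}\in[1,\infty].
\]
The ratio $R_x(\xi)$ does not depend on the coordinates. The following is our analogue of the Ahlfors finiteness theorem.

\begin{lemma}\label{lem:ahlfors}
$\displaystyle\sum_{x\in V\cap F}\EE\int_{D_x}R_x(\xi)^2\,\dd\nu_x(\xi)\lesssim_G1.$
\end{lemma}

We first use it to prove geometric finiteness.

\begin{proof}[Proof of Theorem \ref{thm:hull}]
Let $K$ be a cluster. For almost every $\xi$, with $x\in K$ chosen so that $\xi\in D_x$, Lemma \ref{lem:ahlfors} shows that $H=H_x(\xi)$ is finite. Define the \textbf{apex} $q_K(\xi)=(z_x,H)\in\HH^3$. Let $m_K$ be the image under $q_K$ of the measure on $\Sph$ that equals $R_x^2\,\dd\nu_x$ on each $D_x$, $x\in K$. By \eqref{eq:poisson}, this measure on $\Sph$ can also be written as $(H/h_y)^2\,\dd\nu_y$ for any $y\in\HH^3$.

Consider the field $w_K(y)=m_K(B(y,1))$. If $q_K(\xi)\in B(y,1)$ then $H/h_y\leq e$, so $w_K\leq e^2$. Two applications of mass transport give
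\[
\|w\|_2^2\lesssim\Bigl\langle\sum_Kw_K\Bigr\rangle\lesssim\EE\sum_Km_K(F)=\sum_{x\in V\cap F}\EE\int_{D_x}R_x^2\,\dd\nu_x\lesssim_G1.
\]

Let $y\in\widehat K$, and put a typical $\xi\in D_x$ at infinity. The Euclidean half-ball of radius $\sqrt2H$ about $(z_x,0)$ is hyperbolically convex and contains $K$. Its hyperbolic $1$-neighbourhood lies in the concentric half-ball of radius $e\sqrt2H<4H$. Therefore
\[
e^{\dist(y,q_K(\xi))}\leq2\cosh\dist(y,q_K(\xi))=\frac{|z_y-z_x|^2+h_y^2+H^2}{h_yH}\leq\frac{17H}{h_y}.
\]
It follows that
\[
1=\nu_y(\Sph)\leq17^2\int e^{-2\dist(y,q)}\,\dd m_K(q)\lesssim\int e^{-2\dist(y,y')}w_K(y')\,\dd y'\lesssim\sum_{n\geq0}A_nw_K(y).
\]
By \eqref{eq:annulus}, the field $I_K=\mathbf 1_{\widehat K}$ thus satisfies $\|I\|_2\lesssim\sum_ne^{-\varepsilon n}\|w\|_2\lesssim_G1$.

The second assertion of the theorem is \eqref{eq:ball} applied to $I$. For the first, note that $\|I\|_2^2=\EE\sum_K\vol(\widehat K\cap F)$. If the hull of $K$ meets $B(y,1)$, then $\widehat K\cap B(y,2)$ contains a unit ball, and $B(y,2)$ is covered by boundedly many translates of $F$.
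\end{proof}

To prove Lemma \ref{lem:ahlfors} we work in the Hilbert space $\cL$ of square-integrable real $1$-forms on $\Sph$. For $u\in\cL$, let $[u]$ be the measure $|u|^2\,\dd\mathrm{area}$, whose total mass is $\|u\|^2$. Since $\Sph$ is two-dimensional, $[u]$ depends only on the conformal structure. In particular $\Gamma$ acts on $\cL$ by isometries. For $x,y\in\HH^3$ let
\[
\beta_{x,y}=\tfrac12\,\dd\log\frac{\dd\nu_x}{\dd\nu_y}\in\cL.
\]
These forms are smooth, and $\beta_{x,y}+\beta_{y,y'}=\beta_{x,y'}$. Let $\cL_K$ be the closed span of $\{\beta_{x,y}:x,y\in K\}$. Since $K$ is connected, $\cL_K$ is also the closed span of the forms $\beta_e$ indexed by the oriented open edges $e$ of $K$.

Thus $\cL_K$ has boundedly many generators per vertex. The next, deterministic, lemma shows that if $K$ looks wide from $\xi$ then $\cL_K$ contains a form of bounded norm that is large at $\xi$. Comparing the two facts will bound the width.

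\begin{lemma}\label{lem:test}
There exists $R_0=R_0(G)$ with the following property. If $\xi\in D_x$ and $R_0\leq R<R_x(\xi)$, then some finite linear combination $u$ of the forms $\beta_{y,x}$, $y\in K_x$, satisfies
\[
\|u\|\lesssim_G1\qquad\text{and}\qquad\frac{\dd[u]}{\dd\nu_x}(\xi)\geq\frac{R^2}2,
\]
where we take the continuous version of the density.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:test}]
Put $\xi$ at infinity with $x=(0,1)$, so that $h_y\leq1$ on $K_x$. Edges have bounded hyperbolic length, so there is $\kappa=\kappa(G)$ such that $|z_y-z_{y'}|\leq\kappa h_y$ whenever $y$ and $y'$ are adjacent. Let $R_0=\max\{4\kappa,2\}$. Follow an open path from $x$ until it first has $|z|\geq R$, and rotate so that its last vertex lies over the positive real axis. Every vertex of this path has Euclidean norm at most $2R$.

For $0<t\leq R$, let $y(t)$ be the first vertex of the path with $\operatorname{Re}z\geq t$. Then
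\begin{equation}\label{eq:overshoot}
t\leq\operatorname{Re}z_{y(t)}\leq t+\kappa h_{y(t)}.
\end{equation}
Define a finitely supported signed measure of total mass zero by
\[
\sigma=\frac2R\int_{R/2}^R\delta_{y(t)}\,\dd t-\frac2R\int_0^{R/2}\delta_{y(t)}\,\dd t,
\]
and let
\[
u=\sum_y\sigma(y)\beta_{y,x}=-\sum_y\sigma(y)\,\dd\log\bigl(|\zeta-z_y|^2+h_y^2\bigr),\qquad\zeta\in\mathbb C.
\]
Put $Z=\sum_y\sigma(y)z_y$. By \eqref{eq:overshoot}, $\operatorname{Re}Z\geq R/2-\kappa\geq R/4$. As $\zeta\to\infty$ we have $u=2\,\dd\operatorname{Re}(Z/\zeta)+O(|\zeta|^{-3})$, while $\nu_x$ has density $\pi^{-1}(1+|\zeta|^2)^{-2}$. Hence $\frac{\dd[u]}{\dd\nu_x}(\xi)=4\pi|Z|^2\geq R^2/2$.

It remains to bound the norm. On $\{|\zeta|\geq4R\}$, the gradient of each logarithm above differs from that of $\log|\zeta|^2$ by $O(R/|\zeta|^2)$. Since $\sigma$ has total mass zero and total variation at most $2$, this region contributes $O(1)$ to $\|u\|^2$.

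For the inner region let $\omega(t)=t+i\operatorname{Im}z_{y(t)}$, so that $|\omega(t)|\leq2R$ and $|\omega(t)-\omega(s)|\geq|t-s|$. By \eqref{eq:overshoot}, $|\zeta-\omega(t)|\leq(1+\kappa)(|\zeta-z_{y(t)}|^2+h_{y(t)}^2)^{1/2}$, and so $|u(\zeta)|\lesssim_GR^{-1}\int_0^R|\zeta-\omega(t)|^{-1}\,\dd t$. Therefore
\begin{align*}
\int_{|\zeta|\leq4R}|u|^2&\lesssim_G\frac1{R^2}\int_0^R\!\!\int_0^R\!\!\int_{|\zeta|\leq4R}\frac{\dd\mathrm{area}(\zeta)}{|\zeta-\omega(t)||\zeta-\omega(s)|}\,\dd s\,\dd t\\
&\lesssim\frac1{R^2}\int_0^R\!\!\int_0^R\Bigl(1+\log\frac R{|t-s|}\Bigr)\dd s\,\dd t\lesssim1.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:ahlfors}]
Fix a cluster $K$ with set of oriented open edges $E_K$, and write $e^-$ for the tail of $e$. Define $Tu=(\langle u,\beta_e\rangle_\cL)_{e\in E_K}$ for those $u\in\cL$ for which this sequence is in $\ell^2(E_K)$. The operator $T$ is closed, and its kernel is $\cL_K^\perp$.

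It is also densely defined. There are finitely many orbits of edges, so $[\beta_e]\lesssim_G\nu_{e^-}$. If $u$ is supported in $D_x$ with $x\in K$, then \eqref{eq:summable} gives
\[
\sum_{e\in E_K}\langle u,\beta_e\rangle_\cL^2\leq\|u\|^2\sum_{e\in E_K}[\beta_e](D_x)\lesssim_G\|u\|^2\sum_{y\in K}\nu_y(D_x)<\infty.
\]
Such forms span a dense subspace, because the sets $D_x$ partition $\Sph$.

Let $T=J|T|$ be the polar decomposition, so that $J$ is a partial isometry with initial space $\cL_K$. Set
\[
u_e=J^*\delta_e\qquad\text{and}\qquad\mu_K=\sum_{e\in E_K}[u_e].
\]
The construction is canonical, so the forms $u_e$ are a factor. (They are measurable because the graph of $T$ is the orthogonal complement of the countable family $(\beta_e,-\delta_e)$, and $J$ is a Borel function of the projection onto this graph.) Let each vertex $y$ send to each $x\in K_y$ the mass $\sum_{e:\,e^-=y}[u_e](D_x)$, the sum being over open edges. Since $\|u_e\|\leq1$, the vertex $y$ sends at most $\deg(y)$ in total. Mass transport gives the dimension count
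\begin{equation}\label{eq:trace}
\sum_{x\in V\cap F}\EE\,\mu_{K_x}(D_x)\leq\sum_{y\in V\cap F}\deg(y).
\end{equation}

Every $u\in\cL_K$ has the expansion $u=J^*Ju=\sum_e(Ju)(e)\,u_e$, in which $\sum_e(Ju)(e)^2=\|u\|^2$. Pointwise Cauchy--Schwarz gives
\[
\frac{\dd[u]}{\dd\nu_x}(\xi)\leq\|u\|^2\,\frac{\dd\mu_K}{\dd\nu_x}(\xi)\qquad\text{for almost every $\xi\in D_x$.}
\]
Outside a single null set, the density of $\mu_K$ is finite and this holds for all finite rational combinations of the forms $\beta_{y,x}$, $y\in K$. By continuity in the coefficients, it then holds there for all finite real combinations. We may therefore apply it to the form given by Lemma \ref{lem:test}, although that form depends on $\xi$. Letting $R$ increase to $R_x(\xi)$ when $R_x(\xi)>R_0$, we obtain
\[
R_x(\xi)^2\lesssim_G1+\frac{\dd\mu_{K_x}}{\dd\nu_x}(\xi)\qquad\text{for almost every $\xi\in D_x$.}
\]
Integrating over $D_x$ and using \eqref{eq:trace} proves the lemma.
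\end{proof}

It remains to read off the dimension from the volume of the hull.

\begin{proof}[Proof of Theorem \ref{thm:jump}]
If $p>p_u$, the limit set of the infinite cluster is closed and has full measure by Theorem \ref{thm:growth}, so it equals $\Sph$.

Let $p\leq p_u$, and let $N_n$ be the largest size of a subset of $\Lambda(K_o)$ whose points are separated by angles at least $e^{-n}$ as seen from $o$. The rays from $o$ to these points lie in the closed convex hull of $K_o$. Two points at distance $t$ from $o$ that subtend an angle $\vartheta$ are at distance $\ell$ from each other, where $\sinh(\ell/2)=\sinh t\,\sin(\vartheta/2)$. The unit balls centred at distance $n+3$ along these rays are therefore disjoint, and they lie in $\widehat K_o\cap B(o,n+4)$. Theorem \ref{thm:hull} gives $\EE N_n\lesssim_Ge^{(2-\varepsilon)n}$. By Markov's inequality and Borel--Cantelli, almost surely $N_n\leq n^2e^{(2-\varepsilon)n}$ for all large $n$. Thus $\Lambda(K_o)$ has upper Minkowski dimension at most $2-\varepsilon$. Since $o$ is an arbitrary vertex, the same holds for every cluster.
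\end{proof}

\begin{thebibliography}{99}
\footnotesize

\bibitem{AFH} M.~Ab\'ert, M.~Fr\c{a}czyk and B.~Hayes. Co-spectral radius for countable equivalence relations. arXiv:2205.06692.

\bibitem{Ahl} L.~V.~Ahlfors. Finitely generated Kleinian groups. \emph{Amer. J. Math.} 86, 1964.

\bibitem{BS96} I.~Benjamini and O.~Schramm. Percolation beyond $\mathbb Z^d$, many questions and a few answers. \emph{Electron. Comm. Probab.} 1, 1996.

\bibitem{BS01} I.~Benjamini and O.~Schramm. Percolation in the hyperbolic plane. \emph{J. Amer. Math. Soc.} 14, 2001.

\bibitem{BJ} C.~J.~Bishop and P.~W.~Jones. Hausdorff dimension and Kleinian groups. \emph{Acta Math.} 179, 1997.

\bibitem{BK} R.~M.~Burton and M.~Keane. Density and uniqueness in percolation. \emph{Comm. Math. Phys.} 121, 1989.

\bibitem{Cor} K.~Corlette. Hausdorff dimensions of limit sets I. \emph{Invent. Math.} 102, 1990.

\bibitem{CHV} E.~Cs\'oka, V.~Harangi and B.~Vir\'ag. Entropy and expansion. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 56, 2020.

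\bibitem{Cz} J.~Czajkowski. One-point boundaries of ends of clusters in percolation in $\HH^d$. arXiv:1804.05948.

\bibitem{Fol} H.~F\"ollmer. An entropy approach to the time reversal of diffusion processes. In \emph{Stochastic Differential Systems}, Springer, 1985.

\bibitem{Fr} M.~Fr\c{a}czyk. Infinitesimal containment and sparse factors of iid. arXiv:2512.09301.

\bibitem{Gab} D.~Gaboriau. Invariant percolation and harmonic Dirichlet functions. \emph{Geom. Funct. Anal.} 15, 2005.

\bibitem{Hay} B.~Hayes. Coamenability and cospectral radius for orbit equivalence relations. arXiv:2410.16480.

\bibitem{HL} I.~Hueter and S.~P.~Lalley. Anisotropic branching random walks on homogeneous trees. \emph{Probab. Theory Related Fields} 116, 2000.

\bibitem{H19} T.~Hutchcroft. Percolation on hyperbolic graphs. \emph{Geom. Funct. Anal.} 29, 2019.

\bibitem{HP} T.~Hutchcroft and M.~Pan. Dimension jump at the uniqueness threshold for percolation in $\infty+d$ dimensions. arXiv preprint, December 2024.

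\bibitem{HP2} T.~Hutchcroft and M.~Pan. Percolation at the uniqueness threshold via subgroup relativization. arXiv:2409.12283.

\bibitem{Lal} S.~P.~Lalley. Percolation clusters in hyperbolic tessellations. \emph{Geom. Funct. Anal.} 11, 2001.

\bibitem{OAI} OpenAI. Nonuniqueness of percolation on nonamenable quasi-transitive graphs. Preprint, github.com/openai/math, September 2026.

\bibitem{Os} D.~V.~Osin. Relatively hyperbolic groups: intrinsic geometry, algebraic properties, and algorithmic problems. \emph{Mem. Amer. Math. Soc.} 179, 2006.

\bibitem{Sak} K.~Sakamoto. Continuity for random walks in hyperbolic percolation: drift, entropy, and dimension. arXiv:2609.08519.

\bibitem{Sch} R.~H.~Schonmann. Stability of infinite clusters in supercritical percolation. \emph{Probab. Theory Related Fields} 113, 1999.

\bibitem{SWX} V.~Sidoravicius, L.~Wang and K.~Xiang. Limit set of branching random walks on hyperbolic groups. \emph{Comm. Pure Appl. Math.} 76, 2023.

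\bibitem{Sul} D.~Sullivan. On the ergodic theory at infinity of an arbitrary discrete group of hyperbolic motions. In \emph{Riemann Surfaces and Related Topics}, Ann. of Math. Stud. 97, 1981.

\bibitem{Tim} \'A.~Tim\'ar. Neighboring clusters in Bernoulli percolation. \emph{Ann. Probab.} 34, 2006.

\end{thebibliography}
\end{document}
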